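# Hilbert's fourteenth problem for group actions on affine four-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kernel of every locally nilpotent derivation of a polynomial ring in four variables over a field of characteristic zero is finitely generated. Four was the only undecided number of variables. More generally, for any action of a unipotent group on an affine space of any dimension, a ring of invariants of transcendence degree at most three is finitely generated and Gorenstein. Both bounds are sharp.

## 1. Introduction

Let $k$ be a field of characteristic zero and $k^{[n]}$ the polynomial ring in $n$ variables. A locally nilpotent derivation $D$ of $k^{[n]}$ defines a degree function $\deg_D$, whose ring of elements of degree $\le 0$ is $\ker D$.

Daigle [Dai] proves that $\deg_D$ is *tame*: each $k$-derivation raises degrees by a bounded amount. He also gives conditions under which a ring with a degree function is finitely generated over its subring of elements of degree $\le0$. The more basic question is whether that subring is itself finitely generated. For $\deg_D$, this is Hilbert's fourteenth problem for actions of $\mathbb G_a$ on $\mathbb A^n$.

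The best previous results are the following; see [Fr] for the history.

* Zariski [Za] proved that $L\cap k^{[n]}$ is finitely generated for every intermediate field $L$ of transcendence degree at most 2 over $k$. This settles $n\le3$.
* After examples of Roberts ($n=7$) and Freudenburg ($n=6$), Daigle and Freudenburg [DF1] found kernels that are not finitely generated for all $n\ge5$.
* For $n=4$, finite generation was proved by Daigle and Freudenburg [DF2] for triangular derivations, and by Bhatwadekar and Daigle [BD] for locally nilpotent derivations that annihilate a variable. Kuroda [Ku] showed that it can fail for derivations of $k^{[4]}$ that are not locally nilpotent.
* Tevelev [Te] proved finite generation for *linear* actions of $\mathbb G_a^2$ in dimension at most 5, and gave a linear counterexample in dimension 7.

We settle the remaining case $n=4$.

**Theorem 1.1.** *Let a unipotent algebraic group $G$ act algebraically on $\mathbb A^n_k$. If $(k^{[n]})^G$ has transcendence degree at most $3$, then it is a finitely generated Gorenstein $k$-algebra.*

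**Corollary 1.2.**

1. *The kernel of every locally nilpotent derivation of $k^{[4]}$ is finitely generated and Gorenstein.*
2. *Every algebraic action of a linear algebraic group on $\mathbb A^4_k$ has a finitely generated ring of invariants.*

The actions need not be linear. The example of [DF1] acts on $\mathbb A^5$ and has invariants of transcendence degree 4, so neither bound can be raised.

**Method.** We describe the ring of invariants $A$ by finitely many divisorial degree functions over an affine threefold $V$. Section 3 shows that $A$ is finitely generated if $V$ has rational singularities and the degree functions are suitably placed. The vanishing of $H_3(\mathbb C^n)$ supplies the missing local generator. Sections 4–6 construct such a $V$, using the minimal model program and a process of affine blow-ups. This process terminates because divisorial degree functions are tame.

Several ingredients have precedents. The topology of a contractible variety is compared with that of its $\mathbb G_a$-quotient in [KS]. Divisor classes on rational singularities are detected on the link in [KM2, §12.1]. The use of log minimal models for affine varieties goes back to Miyanishi and Tsunoda. Section 6 is a weighted form of Néron's smoothening process.

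**Conventions.** Until Section 7 the ground field is $\mathbb C$. Singular homology and cohomology have rational coefficients unless stated otherwise. The terms klt, plt and dlt are as in [KM]. We use freely that klt singularities are rational, and that rational singularities are Cohen–Macaulay and preserved by finite quotients.

## 2. Factorially closed subalgebras

Put $B=\mathbb C^{[n]}$ and $X=\operatorname{Spec}B$. A subalgebra $A\subset B$ is *factorially closed* if $0\ne ab\in A$ implies $a,b\in A$. Then $A$ is a UFD, its primes remain prime in $B$, and $A=K\cap B$, where $K=\operatorname{Frac}A$. Write $v_p$ for the valuation of $K$ given by a prime $p\in A$.

Call $A$ *admissible* if, in addition, $A_h$ is finitely generated for some $0\neq h\in A$. An *$A$-variety* is a normal variety $U$ with function field $K$ whose prime divisors give exactly the valuations $v_p$. In particular $\mathcal O(U)=A$.

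**Lemma 2.1.** *Let $A$ be admissible, of transcendence degree $r$.*

1. *Each $v_p$ is divisorial, and there is a smooth quasi-affine $A$-variety.*
2. *For any $A$-variety $U$, the rational map $q:X\dashrightarrow U$ is defined outside a set of codimension at least $2$. The hypersurface $\{p=0\}\subset X$ dominates the divisor of $U$ given by $v_p$.*
3. *Let $A'\subset A_0\subset A$ be subalgebras, with $A_0$ normal and finitely generated, and let $L=\operatorname{Frac}A'$. If $A_0\otimes_{A'}L=A\otimes_{A'}L$, then $(A_0)_a=A_a$ for some $0\ne a\in A'$.*

*Proof.* (1) The residue field of $B_{(p)}$ has transcendence degree $n-1$ over $\mathbb C$, and at most $n-r$ over the residue field of $A_{(p)}$. So $A/pA$ has transcendence degree $r-1$.

Choose a normal finitely generated $A_0\subset A$ containing $h$, with $(A_0)_h=A_h$. Arrange that for each prime $p\mid h$ it contains $r-1$ elements algebraically independent modulo $p$. Every $v_p$ is then a prime divisor of $\operatorname{Spec}A_0$. Remove the singular locus and the other components of $\{h=0\}$.

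(2) If a prime of $B$ divides a nonzero element of $A$, it belongs to $A$. Hence its local ring either contains $K$ or dominates some $A_{(p)}$.

(3) Since $A_h$ is finitely generated, $A\subset(A_0)_g$ for some nonzero $g\in A_0$. So only finitely many prime divisors of $\operatorname{Spec}A_0$ occur as poles of elements of $A$. By hypothesis, none dominates $\operatorname{Spec}A'$. Take $a$ vanishing on all of them. ∎

We will prove the following statement.

**Theorem 2.2.** *Let $A\subset B$ be factorially closed of transcendence degree $3$, and assume*

$$B_h\text{ is a polynomial ring over }A_h\text{ for some }0\neq h\in A.\tag{C}$$

*Then $A$ is finitely generated and Cohen–Macaulay.*

Such an $A$ is admissible, since $A_h$ is a quotient of $B_h$. In Sections 3, 5 and 6, $A$ satisfies the hypotheses of Theorem 2.2.

## 3. A finiteness criterion

**Definition 3.1.** A *good model* of $A$ consists of the following data.

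* **(G1)** A normal affine threefold $V$ with rational singularities and function field $K$; a projective birational morphism $\beta:Y\to V$ with $Y$ normal; and a finite set $N\subset V$ containing every point whose fibre has dimension 2. Put $V^*=V\setminus N$ and $Y^*=\beta^{-1}(V^*)$.
* **(G2)** An effective Cartier divisor $\Delta$ on $Y^*$, ample over $V^*$, such that $U=Y^*\setminus\operatorname{Supp}\Delta$ is an $A$-variety.

We require one further condition.

* **(G3)** For $o\in N$, let $M\subset Y$ be the preimage of a small sphere about $o$, in some affine embedding of $V$. Then $c_1(\mathcal O(\Delta))$ vanishes in $H^2(M\cap\operatorname{Supp}\Delta)$.

**Proposition 3.2.** *If $A$ has a good model, then $A$ is finitely generated and Cohen–Macaulay.*

*Proof.* The inclusions $\mathcal O(V)\subset A\subset B$ give a morphism $\pi:X\to V$. By Lemma 2.1(2), $Z=\pi^{-1}(N)$ has codimension at least 2. Put $X^*=X\setminus Z$.

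The morphism $U\to V^*$ is affine by (G2). Since $q$ is defined in codimension one, it extends to a morphism $q:X^*\to U$. Let $U^\circ$ be the smooth locus of $U$.

**Step 1. The image of $H_3(U^\circ)\to H_3(U)$ lies in $q_*H_3(X^*)$.**

Take $h$ as in (C). Multiply it by a nonzero $h_1\in\mathcal O(V)$ such that $U^\circ\to V$ is an isomorphism over $\{h_1\neq0\}$, and then make it squarefree. The open set $U_h=\{h\neq0\}\subset U^\circ$ is now $\operatorname{Spec}A_h$, and $X_h\cong U_h\times\mathbb A^{n-3}$ over $U_h$.

Let $U_1$ be $U^\circ$ minus the singular locus of the divisor $\{h=0\}$. Let $X_1$ be $q^{-1}(U_1)$ minus the singular locus of $\{h=0\}\subset X$. The equation $h=0$ defines smooth reduced divisors $D_U\subset U_1$ and $D_X\subset X_1$. Hence $q^*$ maps the first of the following Gysin sequences to the second:

$$H^2(U_h)\to H^1(D_U)\to H^3(U_1)\to H^3(U_h),$$
$$H^2(X_h)\to H^1(D_X)\to H^3(X_1)\to H^3(X_h).$$

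It is an isomorphism on the outer terms. Each component of $D_U$ is dominated by a component of $D_X$, and a dominant morphism of smooth varieties has image of finite index on $\pi_1$. So $q^*$ is injective on the second term, and therefore on the third.

The map $H^3(U^\circ)\to H^3(U_1)$ is also injective, because the complement has codimension at least 2. Dually, $H_3(X_1)\to H_3(U^\circ)$ is surjective. This proves Step 1.

**Step 2. Localization.**

For $o\in N$, let $V_o$ be the part of $V$ in the open ball of radius $2\varepsilon$ about $o$. Let $Y_o,Y_o^*,U_o$ be its preimages in $Y,Y^*,U$. Let $M=M_o\subset Y$ be the preimage of the sphere of radius $\varepsilon$.

For small $\varepsilon$, semialgebraic triviality gives $Y_o^*\cong M\times(0,2\varepsilon)$, compatibly with any given finite collection of algebraic subsets. The same holds on a fixed resolution of $Y$. An analytic divisor $\Lambda$ cuts out a 3-cycle on the preimage of the sphere, which we denote by $\operatorname{lk}\Lambda$.

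We claim that

$$\bigoplus_{o\in N}H_3(U_o)\longrightarrow H_3(U)\quad\text{is injective.}\tag{1}$$

Let $j:V^*\to V$ be the inclusion, and put $\mathcal F=R(U\to V^*)_*\mathbb Q_U$. Artin's theorem [BBD, 4.1.1] says that direct image under an affine morphism preserves ${}^pD^{\le0}$. Extension by zero does so too, and $\mathbb Q_U[3]\in{}^pD^{\le0}$. Thus $j_!\mathcal F[3]\in{}^pD^{\le0}$. Since $V$ is affine, $H^4(V,j_!\mathcal F)=0$. The exact sequence

$$H^3(U)\to\bigoplus_{o\in N}H^3(U_o)\to H^4(V,j_!\mathcal F)$$

now gives (1) by duality.

Let $T$ be a component of $Z$ of codimension 2, with $\pi(T)=o$. Choose an affine plane meeting $T$ transversally at a general point $x$. Since $x$ is isolated in the intersection of the plane with $Z$, for small $\varepsilon$ it has a neighbourhood $S_T$ in the plane that is finite over $V_o$ and meets $Z$ only at $x$. Consequently

$$\Sigma_T=q_*(S_T\setminus\{x\})$$

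is a closed analytic divisor in $Y_o^*$. It lies in $U_o$, so it is **disjoint from $\Delta$**.

Since $H_3(X)=0$, the group $H_3(X^*)$ is spanned by small 3-spheres linking the components $T$. Their images under $q$ are homologous to the cycles $\operatorname{lk}\Sigma_T$. Combining Step 1 with (1), we obtain for each $o\in N$:

$$\operatorname{im}\bigl(H_3(M\cap U^\circ)\to H_3(M)\bigr)\ \subset\ \sum_{\pi(T)=o}\mathbb Q\,[\operatorname{lk}\Sigma_T].\tag{2}$$

**Step 3. There are a meromorphic function $\psi$ on $V_o$ and integers $m>0$ and $m_T$ such that**

$$\operatorname{div}\psi=\sum m_T\Sigma_T-m\Delta\quad\text{on }Y_o^*.\tag{3}$$

Take a projective resolution $\rho:\tilde Y\to Y$ that is an isomorphism over the smooth locus and has simple normal crossing exceptional divisor. Tildes will denote preimages of spaces and strict transforms of divisors. Then $\tilde M$ is a closed oriented 5-manifold.

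Put $\Theta=\tilde M\setminus U^\circ$. A component of $\operatorname{Sing}Y^*$ not contained in $\Delta$ meets $\Delta$ in finitely many points. So for small $\varepsilon$, the set $\Theta$ is the disjoint union of two closed parts, one over $\Delta$ and one away from $\Delta$. The class $c_1(\rho^*\Delta)$ vanishes on the first part by (G3), and trivially on the second. It therefore lifts to

$$H^2(\tilde M,\Theta)\cong H_3(M\cap U^\circ).$$

By (2), there are $n_T\in\mathbb Q$ such that the link of $\rho^*\Delta-\sum n_T\tilde\Sigma_T$ lies in the kernel of $\rho_*:H_3(\tilde M)\to H_3(M)$.

Let $M_s=M\cap\operatorname{Sing}Y$. Since $H_3(\tilde M,\tilde M_s)\cong H_3(M,M_s)$, this kernel comes from $H_3(\tilde M_s)$. The latter group is spanned by the links of the analytic components of the exceptional divisor of $\rho$. After adding a rational combination of these components and taking closures, we get a $\mathbb Q$-divisor on $\tilde Y_o$ whose Chern class vanishes on $\tilde Y_o^*$.

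The kernel of $H^2(\tilde Y_o)\to H^2(\tilde Y_o^*)$ is spanned by the divisors in the fibre over $o$. Adding a combination of those, we obtain

$$\Lambda=\rho^*\Delta-\sum n_T\tilde\Sigma_T+\mathcal E,\qquad c_1(\Lambda)=0\in H^2(\tilde Y_o).$$

Here every component of $\mathcal E$ is $\rho$-exceptional or lies over $o$.

The space $V_o$ is Stein and has rational singularities, so $H^1(\tilde Y_o,\mathcal O)=0$. By the exponential sequence, $\operatorname{Pic}\tilde Y_o$ embeds in the finitely generated group $H^2(\tilde Y_o,\mathbb Z)$. Hence $-m\Lambda=\operatorname{div}\psi$ for some $m>0$. The function $\psi$ descends to a meromorphic function on $V_o$, and (3) follows.

**Step 4. Finite generation.**

Let $\mathcal O_o=\mathcal O^{\mathrm{an}}_{V,o}$. This is an excellent normal local ring, and $\mathcal O_{V,o}\to\mathcal O_o$ is regular and faithfully flat. Let $\mathcal V,\mathcal Y,\mathcal U$ be the base changes of $V^*,Y^*,U$ to $\operatorname{Spec}\mathcal O_o$. They are normal, and

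$$\Gamma(\mathcal U,\mathcal O)=A\otimes_{\mathcal O(V)}\mathcal O_o.$$

Regard $\psi$ as an element of $\operatorname{Frac}\mathcal O_o$. By (3), the support $\Sigma$ of $\operatorname{div}\psi+m\Delta$ on $\mathcal Y$ is disjoint from $\Delta$.

Since $Y$ is normal, the Leray spectral sequence gives $R^1\beta_*\mathcal O_Y\subset R^1(\beta\rho)_*\mathcal O_{\tilde Y}=0$. Since $\mathcal O_o$ is Cohen–Macaulay of dimension 3, it follows that

$$H^1(\mathcal Y,\mathcal O)=H^1(\mathcal V,\mathcal O)=H^2_{\mathfrak m}(\mathcal O_o)=0.\tag{4}$$

The open sets $\mathcal U$ and $\mathcal Y\setminus\Sigma$ cover $\mathcal Y$, and $\psi$ is regular on their intersection. By (4), we can write $\psi=Q-Q'$, with $Q$ regular on $\mathcal U$ and $Q'$ regular on $\mathcal Y\setminus\Sigma$.

Thus $1$ and $Q$ are sections of $\mathcal O(m\Delta)$ with no common zero. As $\Delta$ is relatively ample, they define a finite morphism $\mathcal Y\to\mathbb P^1_{\mathcal V}$. The preimage of $\mathbb A^1_{\mathcal V}$ is $\mathcal U$.

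Let $\mathcal Z$ be the normalization of the closure of the graph of $Q$ in $\mathbb P^1_{\mathcal O_o}$, and let $\ell$ be its closed fibre. Then $\mathcal Z\setminus\ell=\mathcal Y$. Moreover $\dim\ell\le1$, so $\ell$ has codimension at least 2.

The preimage $\mathcal Z_0\subset\mathcal Z$ of $\mathbb A^1_{\mathcal O_o}$ is affine, normal and of finite type over $\mathcal O_o$, and $\mathcal Z_0\setminus\ell=\mathcal U$. Therefore

$$A\otimes_{\mathcal O(V)}\mathcal O_o=\Gamma(\mathcal Z_0,\mathcal O)\tag{5}$$

is a finitely generated $\mathcal O_o$-algebra.

Over $V^*$, the scheme $\operatorname{Spec}A$ equals $U$, which is of finite type. Choose finitely many elements of $A$ that generate it over $V^*$ and generate (5) for every $o\in N$. By faithful flatness, they generate $A$ over $\mathcal O(V)$.

**Step 5. The Cohen–Macaulay property.**

For a closed point $o\notin N$, put $\mathcal Z=Y\times_V\operatorname{Spec}\mathcal O_o$. For every closed point $o\in V$, we now have a normal scheme $\mathcal Z$, projective and birational over $\mathcal O_o$, containing $\operatorname{Spec}(A\otimes\mathcal O_o)$ as an open subset. Its closed fibre $\ell$ has dimension at most 1, so $H^2(\mathcal Z,\mathcal O)=0$. The proof of (4) gives $H^1(\mathcal Z\setminus\ell,\mathcal O)=0$. Hence $H^2_\ell(\mathcal Z,\mathcal O)=0$.

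For a closed point $z\in\ell$, consider the exact sequence

$$H^1_{\ell\setminus z}(\mathcal Z\setminus z,\mathcal O)\to H^2_z(\mathcal Z,\mathcal O)\to H^2_\ell(\mathcal Z,\mathcal O).$$

Its first term vanishes by normality. So the three-dimensional normal local ring $\mathcal O_{\mathcal Z,z}$ has depth 3. By faithfully flat descent, $A$ is Cohen–Macaulay. ∎

It remains to construct a good model.

## 4. The generic structure of $A$

**Proposition 4.1.** *Let $A$ be admissible of transcendence degree $r$, with $1\le r\le3$. There is a factorially closed subalgebra $A'\subset A$, with fraction field $L$, such that*

$$R:=A\otimes_{A'}L=\mathcal O(P\setminus C).$$

*Here $P$ is a normal, projective, geometrically integral $L$-variety of dimension $d\ge1$, and $C$ is an ample $\mathbb Q$-Cartier prime divisor. The pair $(P,C)$ is plt, and $-(K_P+C)$ is ample.*

*Proof.* Call $(L,P,C)$ a *chart* if:

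* $L\supset\mathbb C$ is a subfield algebraically closed in $K$, and $P$ is a normal projective $L$-variety of positive dimension with function field $K$;
* $C$ is a reduced divisor, and every prime divisor of $P\setminus C$ gives one of the valuations $v_p$;
* $K_P+C$ is $\mathbb Q$-Cartier and not pseudo-effective.

Since $A$ is a UFD, the second condition makes $\mathcal O(P\setminus C)$ a localization of $A$.

*Charts exist.* Let $(P,C)$ be a simple normal crossing projective compactification of a smooth quasi-affine $A$-variety. Choose a direction in $X$ along which $q$ is not constant. By Lemma 2.1(2), general lines in this direction lie in the domain of $q$.

A general $(r-1)$-dimensional smooth subfamily gives a dominant, generically finite morphism $\mathbb A^1\times T\to P\setminus C$. After shrinking $T$, it extends to $\phi:\mathbb P^1\times T\to P$. The logarithmic ramification formula says that

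$$K_{\mathbb P^1\times T}+\{\infty\}\times T-\phi^*(K_P+C)$$

is effective. So $K_P+C$ has negative degree on a covering family of curves, and $(\mathbb C,P,C)$ is a chart.

*A minimal chart.* Choose a chart of minimal dimension $d$. Pass to a log resolution, adding all exceptional divisors to $C$; this is still a chart. Run the $(K_P+C)$-minimal model program. It exists and terminates for dlt threefolds over $\mathbb C$ [FA] and for dlt surfaces over $L$ [Ta]. It extracts no divisor, and ends with a $\mathbb Q$-factorial dlt Mori fibre space, which we again call $(P,C)$.

If the base had positive dimension, the generic fibre would be a smaller chart. So $P$ has Picard number one and $-(K_P+C)$ is ample. The ring $R=\mathcal O(P\setminus C)$ contains $A$, so $C\ne0$. Thus $C$ is ample.

*We have $R^\times=L^\times$.* If $d=1$, then $P=\mathbb P^1_L$ and $C$ is a rational point, so this is clear. Suppose that $d\ge2$ and $u\in R^\times\setminus L$. Let $\sigma:P'\to P$ be the normalized graph of $u:P\dashrightarrow\mathbb P^1_L$.

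The fibres of $\sigma$ have dimension at most 1. Hence each exceptional divisor lies over a codimension-two point where a zero and a pole of $u$ meet. These are two components of $C$, so the dlt pair has simple normal crossings there. Locally $u$ is a unit times $x^a/y^b$, and the exceptional divisor is monomial, with log discrepancy zero. Therefore

$$K_{P'}+C'=\sigma^*(K_P+C),$$

where $C'$ is the reduced preimage of $C$. The map $P'\to P\times\mathbb P^1_L$ is finite, so $-(K_{P'}+C')$ is ample over $\mathbb P^1_L$. The generic fibre of the Stein factorization is a chart of dimension $d-1$, a contradiction.

*Conclusion.* By the base-point-free theorem, numerically trivial Cartier divisors on $P$ are torsion. Two distinct components of $C$ would therefore give a unit of $R$ outside $L$. So $C$ is prime and $(P,C)$ is plt.

Put $A'=A\cap L$. We have $R=S^{-1}A$ with $S\subset A\cap R^\times=A'\setminus\{0\}$. Thus $L=\operatorname{Frac}A'$ and $R=A\otimes_{A'}L$. Finally, factors in $A$ of a nonzero element of $A'$ are units of $R$, so they lie in $A'$. ∎

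The algebra $A'$ is factorially closed in $B$ and has transcendence degree at most 2. It is finitely generated by Zariski's theorem.

From now on $r=3$. If $d=3$, then $A=R$ is finitely generated with klt singularities. In that case $Y=V=\operatorname{Spec}A$, $N=\varnothing$, $\Delta=0$ is a good model. We treat $d=1$ and $d=2$ in turn.

## 5. Extracting divisors, and the case $d=1$

**Lemma 5.1.** *Let $V$ be a normal affine threefold with rational singularities and $\mathcal O(V)\subset A$. Let $p_1,\dots,p_s\in\mathcal O(V)$ be pairwise non-associate primes of $A$, whose product $p$ satisfies $\mathcal O(V)_p=A_p$. Suppose that the centres $\Gamma_i$ of the $v_{p_i}$ are distinct curves, and that the reduced surface $F_0=\{p=0\}$ is smooth at their generic points.*

*Then there are $\beta:Y\to V$ and $N$ satisfying (G1), with the following properties.*

1. *The exceptional prime divisors in $Y^*$ are divisors $F_1,\dots,F_s$ giving the valuations $v_{p_i}$. Each $F_i$ is $\mathbb Q$-Cartier, with support $\beta^{-1}(\Gamma_i\setminus N)$.*
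2. *The strict transform of $F_0$ in $Y^*$ maps isomorphically onto $F_0\setminus N$.*
3. *For any positive rationals $a_i$ and sufficiently divisible $m>0$, the divisor $\Delta=m\sum a_i(\operatorname{div}p_i-F_i)$ satisfies (G2). Its support is that strict transform.*

*Proof.* The local ring of $V$ at $\Gamma_i$ is a two-dimensional rational singularity. The divisorial valuation $v_{p_i}$ appears as an exceptional curve $F$ on a resolution of it. By negative definiteness, there is an effective exceptional divisor $\mathcal E$ with $\mathcal E\cdot F<0$ and degree zero on every other exceptional curve.

On a resolution of a rational surface singularity, relatively nef line bundles are globally generated [Li, Theorem 12.1]. So the normalized blow-up of the ideal $H^0(\mathcal O(-\mathcal E))$ has $F$ as its only exceptional curve. Let $J_i$ be the contraction of this ideal to $\mathcal O(V)$, and let $Y$ be the normalized blow-up of $\prod J_i$.

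Put into $N$ the intersections of distinct $\Gamma_i$ and the images of divisors contracted to points. Then $J_i\mathcal O_{Y^*}=\mathcal O(-e_iF_i)$ with $e_i>0$. This gives (1), and shows that $-\sum a_iF_i$ is relatively ample.

The strict transform of $F_0$ is proper and birational over $F_0$. By smoothness, it maps isomorphically over the generic points of the $\Gamma_i$. Enlarging $N$ gives (2). Finally, $v_{p_j}(p_i)=\delta_{ij}$ and $\mathcal O(V)_p=A_p$ give (3). ∎

The case $s=0$ is allowed, and gives $Y=V$ and $\Delta=0$.

**Proposition 5.2.** *If $d=1$, then $A$ has a good model.*

*Proof.* We first show that the surface $W=\operatorname{Spec}A'$ has rational singularities. Apply Proposition 4.1 to $A'$. Either $W$ is klt, or it maps to a curve with generic fibre $\mathbb A^1$. In the second case, the exceptional curves over any point of $W$ lie in one fibre of a $\mathbb P^1$-fibration on a smooth projective surface. Every effective divisor $\mathcal E$ supported in such a fibre has $H^1(\mathcal O_{\mathcal E})=0$. So the singularities are again rational.

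Write $R=L[w]$ with $w\in A$. By Lemma 2.1(3), $A_p=A'[w]_p$ for a product $p=p_1\cdots p_s$ of non-associate primes of $A'$. Replace $w$ by $pw$, and put

$$V=\operatorname{Spec}A'[w]=W\times\mathbb A^1.$$

The centre of $v_{p_i}$ is now the curve $\Gamma_i=\{p_i=w=0\}$, and Lemma 5.1 applies. Enlarge $N$ so that $F_0$ is smooth along each $\Gamma_i\setminus N$.

Identify $F_0\setminus N$ with its strict transform. The restriction of $F_i$ to it is $c_i\Gamma_i$, for some rational $c_i>0$. Choose $a_i=1/c_i$. Then $\Delta\sim-m\sum a_iF_i$, and the latter divisor restricts to

$$-m\sum\Gamma_i=\operatorname{div}(w^{-m}).$$

So $\mathcal O(\Delta)$ is trivial on $\operatorname{Supp}\Delta$, and (G3) holds. ∎

## 6. The case $d=2$

Now $\operatorname{Spec}A'$ is a normal affine curve dominated by an affine space, so $A'=\mathbb C[f]$. By factorial closedness, every $f-c$ with $c\in\mathbb C$ is prime in $A$.

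The generic fibre $\operatorname{Spec}R$ is of finite type and has rational singularities. By Lemma 2.1(3) and openness of the rational locus, there is a finite set $\Xi\subset\mathbb C$ such that

$$A_p,\qquad p=\prod_{c\in\Xi}(f-c),$$

is finitely generated with rational singularities. We fill in the missing fibres one at a time. Translating $f$, consider the case $0\in\Xi$, and put $\mathcal A=A[f/p]$.

**Lemma 6.1.** *There is a normal finitely generated algebra $E_0$ with rational singularities such that*

$$\mathbb C[f,f/p]\subset E_0\subset\mathcal A,\qquad E_0[1/f]=A_p.$$

*Its reduced fibre over $f=0$ is a finite quotient of an irreducible surface with at worst Du Val singularities. The centre of $v_f$ on $E_0$ is not a closed point.*

*Proof.* For $e\ge1$, put $\mathcal A_e=\mathcal A[t]/(t^e-f)$, with its action of the group $\mu_e$ of roots of unity. This is a domain, and $\mathcal A_e/(t)=\mathcal A/(f)$. The $t$-adic order $v$ is a $\mu_e$-invariant divisorial valuation extending $e\,v_f$, and

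$$\mathcal A_e=\{a\in\mathcal A_e[1/t]:v(a)\ge0\}.$$

A *Du Val model* is a $\mu_e$-stable finitely generated subalgebra $E\subset\mathcal A_e$ such that:

* $E$ contains $t$ and $f/p$, and $E[1/t]=\mathcal A_e[1/t]$;
* $\operatorname{Spec}E/tE$ is an integral surface with at worst Du Val singularities.

Adjoining a root of $t$ gives another Du Val model with the same special fibre. We construct a Du Val model on which the centre of $v$ is not a closed point.

**Step 1. A Du Val model exists.**

Consider the degree function $-\operatorname{ord}_C$ on $R$, with Rees algebra and associated graded ring

$$\mathcal R=\bigoplus_{m\ge0}H^0(P,mC)\tau^m,\qquad \operatorname{Gr}R=\mathcal R/\tau\mathcal R.$$

The algebra $\mathcal R$ is finitely generated because $C$ is ample. The element $\tau$ is prime, and $\mathcal R[1/\tau]=R[\tau^{\pm1}]$ is a UFD. So $\mathcal R$ is a UFD, and its canonical class is trivial.

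Since $R$ is a UFD, the ample divisor $-(K_P+C)$ is linearly equivalent to a positive multiple of $C$. For $mC$ very ample, the corresponding affine cone over $(P,C)$ is therefore plt [Ko, Lemma 3.1]. The finite map from $\operatorname{Spec}\mathcal R$ to this cone is étale in codimension one. Thus $(\operatorname{Spec}\mathcal R,\{\tau=0\})$ is plt [KM, 5.20].

By adjunction [KM, 5.50–5.51], $\operatorname{Gr}R\otimes_L\bar L$ is normal, klt and Gorenstein. It is therefore a positively graded surface with at worst a Du Val singularity.

Such a ring is the section ring of a $\mathbb Q$-divisor on $\mathbb P^1$ with at most three non-integral coefficients (see [Pi]). Moving those points to $0,1,\infty$ shows that it equals $\mathcal G\otimes_{\mathbb C}\bar L$ for a graded $\mathbb C$-algebra $\mathcal G$. Let $\mathsf H$ be the linear algebraic group of graded automorphisms of $\mathcal G$.

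Forms of $\mathcal G$ over $\mathbb C((f))$ are classified by $H^1(\mathbb C((f)),\mathsf H)$. By Steinberg's theorem [Se, III.2.3–2.4], this set maps bijectively to $H^1(\mathbb C((f)),\pi_0\mathsf H)$. The absolute Galois group is $\hat{\mathbb Z}$, and every component of $\mathsf H$ contains an element of finite order. So every class comes from a homomorphism $\mu_e\to\mathsf H(\mathbb C)$. For some $e$ we thus have

$$\operatorname{Gr}R\otimes_L\mathbb C((t))\cong\mathcal G\otimes_{\mathbb C}\mathbb C((t)),$$

equivariantly for a diagonal action of $\mu_e$ on the right.

Choose minimal homogeneous generators of $\mathcal G$ that are $\mu_e$-eigenvectors, of degrees $w_i>0$. There are either three, with one relation $g$, or two, with no relation. Lift them to eigenvectors $x_i\in R\otimes_L\mathbb C((t))$. These generate that algebra. The relation, if there is one, has the form $g+g_1$, where $g_1$ has smaller weighted degree.

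Replace $x_i$ by $f^{lw_i}x_i$ with $l\gg0$. Then the $x_i$ lie in $\mathcal A_e\otimes_{\mathbb C[t]}\mathbb C[[t]]$, and the coefficients of $g_1$ lie in $t\mathbb C[[t]]$. Hence $\hat E=\mathbb C[[t]][x_i]$ satisfies $\hat E/t\hat E=\mathcal G$.

Put $\mathcal M=\mathcal A_e[1/t]$ and $E=\hat E\cap\mathcal M\subset\mathcal A_e$. Truncating power series shows that

$$0\to E\to\mathcal M\to(\mathcal M\otimes_{\mathbb C[t]}\mathbb C[[t]])/\hat E\to0$$

is exact. The last term is $t$-power torsion. It follows that $E[1/t]=\mathcal M$ and $E\otimes_{\mathbb C[t]}\mathbb C[[t]]=\hat E$. Finite generation descends along the faithfully flat map $\mathbb C[t]\to\mathbb C[t^{\pm1}]\times\mathbb C[[t]]$. So $E$ is a Du Val model.

**Step 2. Improving a singular centre.**

Suppose that the centre of $v$ on a Du Val model $E$ is a singular point $o$ of the special fibre. It is fixed by $\mu_e$. Let $\mathfrak m\subset E$ be its ideal and $\hat E_o$ its completed local ring.

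The completed special fibre is $\mathbb C[[u_1,u_2]]^\Gamma$ with $\Gamma\subset SL_2(\mathbb C)$ finite. The action of $\mu_e$ lifts to an action of a finite group on $\mathbb C[[u_1,u_2]]$, which can be linearized. So the singularity has homogeneous generators $x_1,x_2,x_3$ that are $\mu_e$-eigenvectors.

Let $w_i$ be their degrees and $g$ their relation, of weighted degree $\delta$. Choose monomials $m_j$, of degrees $\delta_j$, forming a basis of the Jacobian algebra of $g$. We use two classical properties of Du Val singularities (see [Sl]):

* $\delta_j<\delta$ for all $j$;
* if $(b_j)\ne0$, then $g+\sum b_jm_j=0$ has at worst Du Val singularities, all of Milnor number smaller than that of $g$.

We can lift the $x_i$ to eigenvectors so that

$$\hat E_o=\mathbb C[[t,x_1,x_2,x_3]]\Big/\Bigl(g+\sum a_j(t)m_j\Bigr),\qquad a_j\in t\mathbb C[[t]].\tag{6}$$

Indeed, start with a semi-invariant equation lifting $g$. At order $t^l$, a term $t^l\sum\xi_i\,\partial g/\partial x_i$ is removed by substituting $x_i-t^l\xi_i$ for $x_i$. Projection to eigenspaces makes each substitution equivariant, and the substitutions converge $t$-adically.

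Extend $v$ to $\hat E_o$ through the map $\hat E_o\to\hat{\mathcal O}_v$, allowing the value $\infty$. Not all $v(x_i)$ are infinite, since otherwise $v$ would have residue field $\mathbb C$. So

$$\lambda=\min_{i,j}\left\{\frac{v(x_i)}{w_i},\ \frac{\operatorname{ord}_ta_j}{\delta-\delta_j}\right\}$$

is a positive rational number. After adjoining a root of $t$, we may assume that it is an integer.

Choose eigenvectors $y_i\in E$ congruent to $x_i$ modulo $\mathfrak m^{\lambda w_i}\hat E_o$, and put

$$E'=E\bigl[\mathfrak m/t,\ y_1/t^{\lambda w_1},\ y_2/t^{\lambda w_2},\ y_3/t^{\lambda w_3}\bigr].$$

This algebra is $\mu_e$-stable. It lies in $\mathcal A_e$, because $v\ge0$ on its generators. With $X_i=x_i/t^{\lambda w_i}$, flatness gives

$$E'\otimes_E\hat E_o=\hat E_o[X_1,X_2,X_3].$$

Since $\mathfrak mE'=tE'$, this base change does not alter the special fibre. Substitute $x_i=t^{\lambda w_i}X_i$ in (6) and divide by $t^{\lambda\delta}$. We find

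$$E'/tE'=\mathbb C[X_1,X_2,X_3]\Big/\Bigl(g+\sum b_jm_j\Bigr),\qquad b_j=\bigl(a_j/t^{\lambda(\delta-\delta_j)}\bigr)\big|_{t=0}.$$

This is a domain, because the top weighted form $g$ is irreducible. So $E'$ is a Du Val model.

If some $b_j\ne0$, all its special-fibre singularities have smaller Milnor number. If all $b_j=0$, then $v(X_i)=0$ for some $i$, so the centre of $v$ is not the unique singular point. After finitely many repetitions, the centre is either positive-dimensional or a smooth point of the special fibre.

**Step 3. Smooth centres and tameness.**

Suppose that the centre is a smooth point of the special fibre, with ideal $\mathfrak m$ and local parameters $t,x,y$. Then $E[\mathfrak m/t]$ is a Du Val model whose special fibre is the plane with coordinates $x/t,y/t$. Repeat this operation as long as the centre is a closed point.

If the process never stops, then for every $l$ there is a polynomial $P_l\in\mathbb C[t]$ with $v(x-P_l(t))\ge l$. Let $\partial=\partial/\partial x$ for the transcendence basis $t,x,y$. Since $\partial(x-P_l(t))=1$, the degree function $-v$ would be wild, like the one defined by a formal arc in [Dai, §2].

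But $v$ is divisorial, so $\mathcal O_v$ is a localization of a finitely generated algebra. Hence $t^b\partial$ preserves $\mathcal O_v$ for some $b$. As $\partial t=0$, this gives $v(\partial a)\ge v(a)-b$ for all $a$, a contradiction for $l>b$. So the process stops.

**Step 4. Taking the quotient.**

We now have a Du Val model $E$ on which $v$ has positive-dimensional centre. By Elkik's theorem that rational singularities deform [El], $E$ is normal with rational singularities along $t=0$. Elsewhere it is étale over $A_p$.

Take $E_0=E^{\mu_e}$. Its reduced special fibre is $\operatorname{Spec}(E/tE)^{\mu_e}$, and all the assertions follow. ∎

**Proposition 6.2.** *If $d=2$, then $A$ has a good model.*

*Proof.* Apply Lemma 6.1 at every $c\in\Xi$, and glue the resulting varieties along $\operatorname{Spec}A_p$. The result $V$ is affine over $\operatorname{Spec}\mathbb C[f]$, hence affine. It has rational singularities, and $\mathcal O(V)\subset A$.

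Let $\Xi'\subset\Xi$ consist of those $c$ for which the centre of $v_{f-c}$ is a curve. For the other $c\in\Xi$, the valuation $v_{f-c}$ is given by the irreducible fibre over $c$ itself. Thus $\mathcal O(V)$ and $A$ agree after inverting $\prod_{c\in\Xi'}(f-c)$.

The union $F_0$ of the reduced fibres over $\Xi'$ is normal, so Lemma 5.1 applies. Moreover, $F_0$ is a rational homology manifold, because Du Val surfaces are and finite quotients preserve this property. Each set $M\cap\operatorname{Supp}\Delta$ is empty or a link of $F_0$, so its $H^2$ vanishes. This proves (G3). ∎

## 7. Proofs of the main results

*Proof of Theorem 2.2.* Apply Proposition 4.1. A good model exists for $d=3$ by the end of Section 4, for $d=1$ by Proposition 5.2, and for $d=2$ by Proposition 6.2. Proposition 3.2 finishes the proof. ∎

*Proof of Theorem 1.1.* The action is defined over a finitely generated subfield of $k$, which embeds in $\mathbb C$. Invariants commute with field extension. Transcendence degree, finite generation and the Gorenstein property are unaffected by it. So we may assume $k=\mathbb C$. Put $A=B^G$.

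Choose a series $1=G_0\subset\dots\subset G_l=G$ of normal subgroups, with $G_{i+1}/G_i\cong\mathbb G_a$ central in $G/G_i$. Put $B_i=B^{G_i}$. Then $B_{i+1}$ is the kernel of a locally nilpotent derivation $D_i$ of $B_i$ that commutes with $G$. Such kernels are factorially closed [Fr, Chapter 1], so $A$ is factorially closed in $B$.

If $D_i\ne0$, then $B_{i+1}\cap D_i(B_i)$ is a nonzero rational $G$-module. It therefore contains a nonzero invariant $h_i=D_i(s_i)$. The slice theorem gives

$$(B_i)_{h_i}=(B_{i+1})_{h_i}[s_i].$$

So (C) holds with $h=\prod h_i$.

If $A$ has transcendence degree 3, it is finitely generated and Cohen–Macaulay by Theorem 2.2. In smaller transcendence degree, the same holds by Zariski's theorem and normality. A finitely generated Cohen–Macaulay UFD is Gorenstein [Mu]. ∎

*Proof of Corollary 1.2.* If a unipotent group acts nontrivially on $\mathbb A^4$, its invariants have transcendence degree at most 3. Theorem 1.1 for $\mathbb G_a$ gives (1), the zero derivation being trivial.

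For (2), let $G^u$ be the unipotent radical of $G$. By Theorem 1.1, $(k^{[4]})^{G^u}$ is finitely generated. The group $G/G^u$ is linearly reductive, so its invariants in this algebra are finitely generated by Hilbert's theorem. ∎
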